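\documentclass[aps,twocolumn]{revtex4}
\usepackage{amsmath,amssymb,amsthm,bbm}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}
\newcommand{\id}{\mathbbm 1}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\E}{\mathbb E}
\newcommand{\Sep}{\mathrm{Sep}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Den}{\mathcal D(\mathcal H)}
\renewcommand{\qed}{\hfill$\blacksquare$}
\newtheorem{thm}{Theorem}
\newtheorem{obs}[thm]{Observation}

\begin{document}

\title{Reliable Entanglement Verification with an Optimal Number of Runs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A claim of entanglement rests on finitely many runs of an experiment, and the number of runs needed to support it grows with the size of the system. For two $d$-level systems, the confidence-region procedure of Arrazola \textit{et al.} is inconclusive until this number is of order $d^4\ln d$, and it requires a suitable witness to be known. In this work, we construct a procedure that needs no witness and verifies every state at trace distance at least $\gamma$ from the separable set with $O(\min\{d^3/\gamma^4,d^4/\gamma^2\})$ runs. We prove that this is optimal up to a constant factor, even for arbitrary collective measurements. The best previous bounds for this task were $O(d^4/\gamma^2)$ and $\Omega(d^2/\gamma^2)$. We also give an explicit confidence region based on local measurements, which is valid for sources with memory and needs $O(d^5/\gamma^4)$ runs.
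\end{abstract}

\maketitle

\section{Introduction}

Many quantum devices are useful only if they produce or preserve entanglement, and a large collection of methods exists to check that they do \cite{GT}. All of these methods work with finite data, so their conclusions are statistical. As the systems under test become larger, the number of runs behind a trustworthy conclusion becomes a limiting resource.

Arrazola \textit{et al.} \cite{Source} gave such conclusions a precise meaning by using the confidence regions of Christandl and Renner \cite{CR}. Their procedure starts from an entanglement witness and reports either a region of entangled states or the whole state space. It makes no use of a prior distribution. However, the witness has to be supplied by the user, and in total dimension $D$ no state can be verified unless the number of runs $n$ exceeds $2(D^2-1)\ln n$.

Tighter regions have since been found \cite{Regions}. When a witness that detects the state is known and can be measured, its value can now be bounded without any dimensional penalty, even for correlated sources \cite{Witness}. The cost of verifying an \textit{unknown} state has remained open. It was raised by Montanaro and de Wolf \cite{MdW}, who showed that two $d$-level systems require $\Omega(d^2)$ runs. To detect all states at trace distance $\gamma$ from the separable set, B\u{a}descu and O'Donnell \cite{BO} proved that $\Omega(d^2/\gamma^2)$ runs are necessary when $\gamma\gtrsim d^{-1/2}$, while full tomography shows that $O(d^4/\gamma^2)$ are sufficient \cite{Tomo}. They also noted that a geometric result of Aubrun and Szarek \cite{AS} hints at $d^3$ for constant $\gamma$. To our knowledge, neither bound has been improved. Recent work settles the dependence on $\gamma$ at fixed $d$ \cite{Zhang} and gives a dimension-free test at constant Hilbert-Schmidt distance \cite{BM}. The latter does not cover our problem, in which the Hilbert-Schmidt distance may be of order $\gamma/d$.

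In this paper, we determine the optimal number of runs up to a constant factor, jointly in $d$ and $\gamma$. At fixed $\gamma$ it is $\Theta(d^3)$, so verification is cheaper than tomography by a factor $d$. This advantage disappears when $\gamma$ falls to the order of $d^{-1/2}$.

We begin by recalling the framework and stating the result. We then describe the procedure, develop the estimation tools it relies on, and prove the matching lower bound. The last part treats local measurements and sources with memory.

\section{Confidence regions}

Consider $m\geq2$ parties of dimension $d\geq 2$, so that $\mathcal H=(\mathbb C^d)^{\otimes m}$ has dimension $D=d^m$. Our main case is $m=2$. Let $\Den$ be the set of states and $\Sep$ the convex hull of the product states, and put
\begin{equation}
\dist(\rho)=\min_{\sigma\in\Sep}\tfrac12\|\rho-\sigma\|_1 .
\end{equation}
We write $\|\cdot\|_p$ for Schatten norms, $F(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1$ for the fidelity and $\Gamma$ for partial transposition. The letters $c,C$, with or without subscripts, denote positive absolute constants.

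A procedure measures $\rho^{\otimes n}$ and assigns a region of $\Den$ to the outcome. The regions have \textit{confidence level} $1-\epsilon$ if, for every $\rho$, the assigned region contains $\rho$ with probability at least $1-\epsilon$ \cite{CR}. The guarantee then also holds for every mixture $\int P(\rho)\rho^{\otimes n}d\rho$, the form to which Refs.~\cite{CR,Source} reduce a general source by the de Finetti theorem.

Following Ref.~\cite{Source}, we use only two regions. Either we report entanglement, which means assigning $\Den\setminus\Sep$, or we assign $\Den$. The confidence level is then $1-\epsilon$ exactly when no separable state is reported as entangled with probability above $\epsilon$. We say that the procedure has \textit{resolution} $\gamma$ if, in addition, it reports entanglement with probability at least $1-\epsilon$ whenever $\dist(\rho)\geq\gamma$.

Let $n_m(d,\gamma)$ be the least number of runs for which resolution $\gamma$ is possible with $\epsilon=1/3$. A majority vote over $O(\ln(1/\epsilon))$ repetitions reaches any smaller $\epsilon$.

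\begin{thm}\label{main}
There are absolute constants $d_0,\gamma_0>0$ such that, for all $d\geq d_0$ and $0<\gamma\leq\gamma_0$,
\begin{equation}\label{rate}
n_2(d,\gamma)=\Theta\left(\min\left\{\frac{d^3}{\gamma^4},\frac{d^4}{\gamma^2}\right\}\right).
\end{equation}
Moreover, for all $m,d\geq2$ and $0<\gamma\leq1$,
\begin{equation}\label{upper}
n_m(d,\gamma)\leq C\,\frac{d^{m+1}\,m\ln m}{\gamma^4}.
\end{equation}
\end{thm}

For comparison, the procedure of Ref.~\cite{Source} can report entanglement only if its enlarging parameter $\delta$, given by $\delta^2=\frac2n[\ln\frac2\epsilon+(D^2-1)\ln n]$, is below one. At fixed $\gamma$ and $\epsilon$, Theorem \ref{main} lowers the cost from $d^4\ln d$ to $d^3$ for two parties, and from $4^m m$ to $2^m m\ln m$ for $m$ qubits.

The upper bound $O(d^4/\gamma^2)$ in \eqref{rate} follows by estimating $\rho$ to trace distance $\gamma/3$ \cite{Tomo}. We prove \eqref{upper} in Secs.~\ref{procedure} and \ref{tools}, and the lower bound in Sec.~\ref{lower}.

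\section{Entanglement verification procedure}\label{procedure}

The procedure first estimates the state as if it were separable, and then checks the estimate against fresh runs. This strategy is familiar from classical distribution testing \cite{ADK}. Its success here depends on separable states being cheaper to estimate than general ones.

We start by adding a little local noise. Define
\begin{equation}
\Lambda_1(X)=\frac{mX+\Tr(X)\id/d}{m+1},\qquad \Lambda=\Lambda_1^{\otimes m},
\end{equation}
and let $\mathcal C=\Lambda(\Sep)$. This is a compact set of full-rank states. It fits inside a polytope with few vertices, a fact of the kind first established in Ref.~\cite{AS}.

\begin{obs}\label{polytope}
The set $\mathcal C$ lies in the convex hull of pure states $P_1,\dots,P_M$ with $\ln M\leq 2md\ln[e(m+1)]$. Furthermore, $\|X\|_1\leq8\|\Lambda(X)\|_1$ for all Hermitian $X$.
\end{obs}

\textit{Proof:} Put $\ell=md$. The Haar average of $\proj{x}^{\otimes(\ell+1)}$ is proportional to the projector $\Pi$ onto the symmetric subspace, which has dimension $s=\binom{\ell+d}{d-1}\leq[e(m+1)]^d$. By Carath\'eodory's theorem, this average equals a convex combination $\sum_x p_x\proj{x}^{\otimes(\ell+1)}$ of at most $s^2$ terms. Contracting $\ell$ factors with any unit vector $\ket a$ gives
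\begin{equation*}
\sum_xp_x|\langle a|x\rangle|^{2\ell}\proj x\;\propto\;\id+\ell\proj a\;\propto\;\Lambda_1(\proj a).
\end{equation*}
The $m$-fold products of the states $\proj x$ therefore prove the first claim.

Next, $\Lambda_1^{-1}(X)=(1+\frac1m)X-\frac1m\Tr(X)\id/d$. Hence $\Lambda^{-1}$ is a linear combination of channels whose coefficients have absolute sum $(1+2/m)^m<8$.\qed\\

An estimate that is accurate only in trace norm would be expensive to check, so we work with a stronger norm. Call $\tau$ a \textit{reference operator} if $\tau\geq\id/D$ and $\Tr\tau\leq4$. For Hermitian $X$ let
\begin{equation}
\|X\|_\tau^2=\Tr(X\tau^{-1/2}X\tau^{-1/2})=D\Tr(XGXG),
\end{equation}
where $G=(D\tau)^{-1/2}\leq\id$. H\"older's inequality gives
\begin{equation}\label{holder}
\|X\|_1\leq\|\tau^{1/4}\|_4^2\,\|\tau^{-1/4}X\tau^{-1/4}\|_2\leq2\|X\|_\tau .
\end{equation}
Distances in this norm can be measured with few runs, by a variant of the estimators of Ref.~\cite{BOW}.

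\begin{obs}\label{check}
Let $\tau$ be a reference operator, $\hat\sigma$ a state and $n\geq2$. There is an observable $U$ such that, for every state $\rho$, its mean in $\rho^{\otimes n}$ is $\chi=\|\rho-\hat\sigma\|_\tau^2$ and its variance is at most $64D^2/n^2+4D\chi/n$.
\end{obs}

\textit{Proof:} With $A=G\hat\sigma G$, define on two copies
\begin{equation*}
H=D\left[(G\otimes G)\,\mathrm{SWAP}-A\otimes\id-\id\otimes A+\Tr(A\hat\sigma)\id\right].
\end{equation*}
It has mean $\chi$ and $\|H\|_\infty\leq4D$. Let $U$ be the average of $H$ over all $\binom n2$ pairs of copies.

Disjoint pairs are uncorrelated, and each pair has variance at most $16D^2$. Up to a multiple of $\id$, the operator $\Tr_2[(\id\otimes\rho)H]$ equals $DG(\rho-\hat\sigma)G$. The covariance of two pairs that share one copy is the variance of this operator in $\rho$, which is at most $D^2\|G(\rho-\hat\sigma)G\|_2^2\leq D\chi$. Each pair overlaps $2(n-2)$ others, so the variance of $U$ is at most $[16D^2+2(n-2)D\chi]/\binom n2$.\qed\\

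The last ingredient is constructed in Sec.~\ref{tools}. For any $0<\eta\leq1$, it is a measurement on $O(D\ln M/\eta^2)$ copies that always returns a state $\hat\sigma\in\mathcal C$ and a reference operator $\tau$. If the copies are in a state $\sigma\in\mathcal C$, then
\begin{equation}\label{learn}
\E\,\|\sigma-\hat\sigma\|_\tau^2\leq\eta .
\end{equation}

\textbf{Verification procedure.} Given $\gamma$, put $\chi_0=\gamma^2/64$.
\begin{enumerate}
\item Apply $\Lambda$ to every copy.
\item Obtain $\hat\sigma$ and $\tau$ as in \eqref{learn}, with $\eta=\chi_0/40$.
\item Measure $U$ on $\lceil400D/\chi_0\rceil$ further copies.
\item Report entanglement if the result exceeds $\chi_0/2$. Otherwise assign $\Den$.
\end{enumerate}

To analyze it, condition on the output of step 2 and let $\chi=\|\Lambda(\rho)-\hat\sigma\|_\tau^2$. The result of step 3 has mean $\chi$ and variance at most $\chi_0^2/2500+\chi\chi_0/100$.

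If $\rho$ is separable, then \eqref{learn} and Markov's inequality give $\chi\leq\chi_0/4$ with probability at least $0.9$. In that case Chebyshev's inequality bounds the probability of a false report by $0.05$. The total error is at most $0.15$.

If $\dist(\rho)\geq\gamma$, we use only that $\Lambda^{-1}(\hat\sigma)$ is separable. Observation \ref{polytope} and \eqref{holder} give
\begin{equation*}
2\gamma\leq\|\rho-\Lambda^{-1}(\hat\sigma)\|_1\leq8\|\Lambda(\rho)-\hat\sigma\|_1\leq16\sqrt\chi .
\end{equation*}
Thus $\chi\geq\chi_0$ for every output of step 2. By Chebyshev's inequality, entanglement is reported with probability at least $0.95$.

The procedure uses $O(D\ln M/\gamma^4)$ runs, which is \eqref{upper}. It remains to establish \eqref{learn}.

\section{Estimation tools}\label{tools}

A state in $\mathcal C$ has $D^2-1$ parameters, but one pure state drawn from its decomposition carries at most $\ln M$ nats. We will show that the estimation error is controlled by the information in this single draw.

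We use the explicit form \cite{JRSWW} of the recoverability theorem of Fawzi and Renner \cite{FR}. For any state $\Omega$ on finite-dimensional systems $JEK$, the conditional mutual information satisfies
\begin{equation}\label{recov}
I(J:K|E)\geq-2\ln F\big(\Omega_{JEK},\mathcal R(\Omega_{EK})\big).
\end{equation}
Here $\mathcal R$ is the channel from $E$ to $JE$ given by
\begin{equation*}
\mathcal R(X)=\int_{\mathbb R}\Omega_{JE}^{z}\big(\id_J\otimes\Omega_E^{-z}X\Omega_E^{-\bar z}\big)\Omega_{JE}^{\bar z}\,\beta(t)\,dt,
\end{equation*}
with $z=(1+it)/2$ and the probability density $\beta(t)=\frac\pi2(\cosh\pi t+1)^{-1}$.

Several ideas in the next proof have precedents. The chain-rule step is that of information-theoretic de Finetti theorems \cite{BH}. An information bound of $\ln M/n$ is used to select the best of $M$ observables in Appendix A of Ref.~\cite{COPW}, which suggested our argument. Pretty good measurements adapted to a prior underlie recent work on shadow tomography \cite{PGM}. The additional point here is that recovering the single draw already requires the measurement to estimate the whole state.

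\begin{obs}\label{step}
For every reference operator $\tau$, every $\kappa>0$ and every $n\geq1$, there is a measurement on $n$ copies with finitely many outcomes $\tilde\sigma\in\mathcal C$ such that, for all $\sigma\in\mathcal C$,
\begin{equation}\label{stepbound}
\E\,\|\sigma-\tilde\sigma\|_\tau^2\leq\kappa\|\sigma\|_\tau^2+\frac{5D\ln M}{\kappa n}.
\end{equation}
\end{obs}

\textit{Proof:} We first take a finite set $\{\sigma_x\}\subset\mathcal C$ with a prior $\mu(x)$, which will be removed at the end. Fix decompositions $\sigma_x=\sum_j\pi(j|x)P_j$ and consider the state
\begin{equation*}
\Omega=\sum_{x,j}\mu(x)\pi(j|x)\,\proj j\otimes\sigma_x^{\otimes n}
\end{equation*}
on $JK_1\cdots K_n$. Since $J$ is classical, $I(J:K_1\cdots K_n)\leq\ln M$. By the chain rule there is $0\leq r<n$ such that, with $E=K_1\cdots K_r$ and $K=K_{r+1}$,
\begin{equation}\label{cmi}
I(J:K|E)\leq\frac{\ln M}{n}.
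\end{equation}

Let $\omega=\Omega_E$, which is invertible, and define
\begin{equation}
B_y=\mu(y)\int_{\mathbb R}\omega^{-\bar z}\sigma_y^{\otimes r}\omega^{-z}\,\beta(t)\,dt .
\end{equation}
These operators are positive and sum to $\id$. We measure them on $r$ copies and return $\tilde\sigma=\sigma_y$. Because $\Tr(\omega B_y)=\mu(y)$, the outcome $y$ has the same distribution as $x$. Therefore
\begin{equation}\label{pq}
\E\,\|\sigma_x-\sigma_y\|_\tau^2=2D(p-q),
\end{equation}
where $p=\E\Tr(\sigma_xG\sigma_xG)$ and $q=\E\Tr(\sigma_xG\sigma_yG)$. In particular, $p\geq q$.

The state $\Omega_{JE}$ is block diagonal, with blocks $\sum_y\mu(y)\pi(j|y)\sigma_y^{\otimes r}$. Tracing out $E$ in the two arguments of the fidelity in \eqref{recov} thus gives
\begin{align*}
\Omega_{JK}&=\sum_{x,j}\mu(x)\pi(j|x)\,\proj j\otimes\sigma_x,\\
\tilde\Omega_{JK}&=\sum_{x,y,j}\mu(x)\Tr(B_y\sigma_x^{\otimes r})\,\pi(j|y)\,\proj j\otimes\sigma_x .
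\end{align*}
The operator $\sum_j\proj j\otimes GP_jG$ lies between $0$ and $\id$. Its expectation is $p$ in the first state and $q$ in the second. Fidelity does not decrease under partial traces and measurements, and $-2\ln F\geq2(1-F)$. Equations \eqref{recov} and \eqref{cmi} hence imply
\begin{equation*}
\frac{\ln M}{n}\geq2-2\sqrt{pq}-2\sqrt{(1-p)(1-q)}\geq(\sqrt p-\sqrt q)^2 .
\end{equation*}
It follows that $p-q\leq2\sqrt{p\ln M/n}$. Inserting this in \eqref{pq}, and using $Dp=\E\|\sigma_x\|_\tau^2$ and the inequality of arithmetic and geometric means, we obtain
\begin{equation}\label{bayes}
\E\left[\|\sigma_x-\sigma_y\|_\tau^2-\kappa\|\sigma_x\|_\tau^2\right]\leq\frac{4D\ln M}{\kappa n}.
\end{equation}

The left side is affine in the prior and in the POVM, regarded as acting on all $n$ copies, and both range over compact convex sets. By the minimax theorem, a single POVM satisfies \eqref{bayes} for every $x$. Finally, the left side is a Lipschitz function of the true state, with a constant depending only on $n$, $D$ and $\kappa$. Choosing $\{\sigma_x\}$ to be a sufficiently fine net of $\mathcal C$ gives \eqref{stepbound}.\qed\\

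The bound is useful when $\|\sigma\|_\tau$ is of order one, whereas $\|\sigma\|_\tau^2$ can be of order $D$ for $\tau=\id/D$. We therefore adapt $\tau$ to the state, using fresh copies in each round.\\

\textbf{Construction of the estimate.} Put $T=\lceil\log_2D\rceil$ and $\tau_0=\id/D$.
\begin{enumerate}
\item For $r=0,\dots,T-1$, apply Observation \ref{step} with $\tau_r$, $\kappa=1/16$ and $\lceil320\cdot2^r\ln M\rceil$ copies. Call the result $\tilde\sigma_r$ and set $\tau_{r+1}=\tau_r/2+\tilde\sigma_r+\id/D$.
\item Apply Observation \ref{step} with $\tau=\tau_T$, $\kappa=\eta/24$ and $\lceil240D\ln M/\eta^2\rceil$ copies. Return the result $\hat\sigma$ together with $\tau$.
\end{enumerate}

\begin{obs}
This construction uses $O(D\ln M/\eta^2)$ copies and satisfies \eqref{learn}.
\end{obs}

\textit{Proof:} The numbers of copies in step 1 grow geometrically and sum to $O(D\ln M)$. By induction, every $\tau_r$ is a reference operator.

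The function $x^{-1/2}$ is operator decreasing. Hence $\tau_{r+1}\geq\tau_r/2$ implies $\|X\|_{\tau_{r+1}}^2\leq2\|X\|_{\tau_r}^2$, and $\tau_{r+1}\geq\tilde\sigma_r$ implies $\|\tilde\sigma_r\|_{\tau_{r+1}}^2\leq\Tr\tilde\sigma_r=1$. The triangle inequality gives
\begin{equation*}
\|\sigma\|_{\tau_{r+1}}^2\leq2+4\|\sigma-\tilde\sigma_r\|_{\tau_r}^2 .
\end{equation*}
Let $u_r=\E\|\sigma\|_{\tau_r}^2$. For $r<T$ we have $2^{-r}D\geq1$, so \eqref{stepbound} yields
\begin{equation*}
u_{r+1}\leq2+\frac{u_r}4+2^{-r}D\leq\frac{u_r}4+3\cdot2^{-r}D .
\end{equation*}
Since $u_0\leq D$, induction gives $u_r\leq12\cdot2^{-r}D$, and so $u_T\leq12$. The expected error in step 2 is then at most $12\eta/24+\eta/2=\eta$.\qed\\

This completes the proof of \eqref{upper}. By returning $\Lambda^{-1}(\hat\sigma)$, one also learns any separable state of two $d$-level systems to trace distance $\gamma$ from $O(d^3/\gamma^4)$ copies. The possibility of learning this class faster than general states was raised in Refs.~\cite{BO,BO2}.

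\section{Lower bound}\label{lower}

We now take $m=2$ and construct two ensembles, one separable and one far from separable, that cannot be told apart with fewer runs than \eqref{rate}. Both are built from random product states whose coefficients have matching low moments. Moment matching is a standard method in classical estimation \cite{WY} and has recently been applied to quantum spectra \cite{FOW}.

Let $k=\lfloor d/2\rfloor$. Each party holds a qubit and a $k$-level system; for odd $d$, all operators are extended by zero. In this section and the Appendix, $P_i=\proj{a_i}\otimes\proj{b_i}$, where the $a_i,b_i\in\mathbb C^k$ are independent Haar-random unit vectors, and $Q_i=P_i-\id/k^2$. Limits refer to $k\to\infty$ and are uniform in the other parameters.

The operator $\E P_i^{\otimes j}$ is the maximally mixed state on a product of two symmetric subspaces. Thus
\begin{equation}\label{hj}
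\|\E P_i^{\otimes j}\|_\infty=\|\E P_i^{\otimes j}\|_2^2=h_j:=\binom{k+j-1}{j}^{-2}.
\end{equation}
For $0\leq\theta\leq k/2$ and any integer $p\geq1$,
\begin{equation}\label{series}
\sum_{j\geq p}\frac{\theta^jh_j}{j!}\leq2\,p!\left(\frac{\theta}{k^2}\right)^p,
\end{equation}
because consecutive terms have ratio $\theta(j+1)/(k+j)^2\leq1/2$ and $h_p\leq(p!)^2/k^{2p}$. We also need the following properties, which are proved in the Appendix.

\begin{obs}\label{random}
There are constants $c_1,C_1$ such that the following hold for $4k^2\leq N\leq c_1k^3$ and $V=\sum_{i=1}^NQ_i$.

(a) With probability $1-o(1)$, $\|V\|_\infty\leq C_1\sqrt N/k$.

(b) With probability $1-e^{-\Omega(k)}$, $\|\sum_iP_i\|_\infty\leq C_1N/k^2$.

(c) With probability $1-o(1)$, $\bra yV^\Gamma\ket y\geq-10^{-3}$ for all unit vectors $y$ of Schmidt rank at most two.
\end{obs}

\textbf{Construction of the ensembles.} For $l=0,\dots,7$, give the point $(l-1)/6$ the mass $\binom7l/64$. The odd values of $l$ define a probability distribution $\nu_{\rm s}$ on $[0,1]$. The even values define a distribution $\nu_{\rm e}$ on $[-1/6,1]$, with mass $1/64$ at $-1/6$. Their moments agree up to order six, since a seventh finite difference annihilates polynomials of degree six.

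On the two qubits, let $\ket{\Phi^+}=(\ket{00}+\ket{11})/\sqrt2$, let $\ket{\psi^-}$ be the singlet, and define
\begin{equation*}
\phi=\tfrac16\id+\tfrac13\proj{\Phi^+},\qquad W_0=\tfrac12\id-\proj{\Phi^+}.
\end{equation*}
The state $\phi$ is separable, being the average of $\proj e\otimes\proj{\bar e}$ over the six Pauli eigenstates. We have $\Tr(W_0\phi)=0$, $\Tr W_0=1$ and $W_0^\Gamma=\proj{\psi^-}$.

Fix $512k^2\leq N\leq c_1k^3$ and $0<t\leq t_0:=2/(C_1+5)$. Draw $w_1,\dots,w_N$ independently from one of the two distributions and set
\begin{align}
\xi&=\frac{\id}{k^2}+\frac1N\sum_{i=1}^Nw_iQ_i,\nonumber\\
\rho&=(1-t)\,\phi\otimes\frac{\id}{k^2}+t\,\frac{\id}4\otimes\xi .\label{ensemble}
\end{align}

The operator $\xi$ is the average of the operators $(1-w_i)\id/k^2+w_iP_i$. Under $\nu_{\rm s}$, therefore, $\rho$ is always a separable state. For any coefficients in $[-1/6,1]$ we have $\xi\geq-\frac1{6N}\sum_iP_i$. Together with $\phi\geq\id/6$ and $t\leq t_0$, this shows that
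\begin{equation}\label{positive}
\Big\|\sum_iP_i\Big\|_\infty\leq\frac{(C_1+1)N}{k^2}\quad\Longrightarrow\quad\rho\geq\frac{\id}{12k^2}.
\end{equation}

\begin{obs}\label{far}
Under $\nu_{\rm e}$, with probability $1-o(1)$, $\rho$ is a state with $\dist(\rho)\geq c_2tk/\sqrt N$.
\end{obs}

\textit{Proof:} Positivity follows from \eqref{positive} and Observation \ref{random}(b). Let $L=\{i:w_i=-1/6\}$. Then $|L|/N\to1/64$ in probability, so we may assume $|L|\geq4k^2$. Condition on the coefficients and apply Observation \ref{random} to $V=\sum_{i\in L}Q_i$. We claim that
\begin{equation}
W=W_0\otimes(V+10^{-3}\id)
\end{equation}
is an entanglement witness. Indeed, for any product vector $\ket{a,b}$ of the two parties,
\begin{equation*}
\bra{a,b}W\ket{a,b}=\bra y(V^\Gamma+10^{-3}\id)\ket y,
\end{equation*}
where $\ket y=(\bra{\psi^-}\otimes\id)\ket{a,\bar b}$ has Schmidt rank at most two. This is nonnegative by part (c).

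Since $V$ is traceless,
\begin{equation*}
\Tr(V\xi)=\frac1N\sum_{i\in L}\sum_{j=1}^Nw_j\Tr(Q_iQ_j).
\end{equation*}
The terms with $j=i$ sum to $-(1-k^{-2})|L|/(6N)$, which tends to $-1/384$. The variables $\Tr(Q_iQ_j)$ belonging to distinct unordered pairs $i\neq j$ are centered and uncorrelated, with variance at most $h_2\leq4/k^4$. Their total contribution thus has variance at most $8/k^4$. With probability $1-o(1)$ we get $\Tr(V\xi)\leq-1/500$, and then
\begin{equation*}
\Tr(W\rho)=\frac t4\left[\Tr(V\xi)+10^{-3}\right]\leq-\frac t{4000}.
\end{equation*}
Consequently $\|W\|_\infty\|\rho-\sigma\|_1\geq t/4000$ for every separable $\sigma$. Part (a) gives $\|W\|_\infty\leq C\sqrt N/k$, and the claim follows.\qed

\begin{obs}\label{close}
Consider any procedure with $n$ runs. Let $f(\rho)$ be its probability of reporting entanglement, with $f(\rho)=0$ if $\rho$ is not a state. If
\begin{equation}
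\lambda:=\frac{3nk^2t^2}{N^2}\leq\frac k2,
\end{equation}
then the averages of $f$ over the two ensembles differ by $O(k^{-1/2})$.
\end{obs}

\textit{Proof:} We change the distribution of the coefficients from $\nu_{\rm s}$ to $\nu_{\rm e}$ one at a time. At step $i$, condition on all $(w_j,P_j)$ with $j\neq i$. By Observation \ref{random}(b), we have $\|\sum_{j\neq i}P_j\|_\infty\leq C_1N/k^2$ except with probability $e^{-\Omega(k)}$. On this event, \eqref{positive} applies for every value of $(w_i,P_i)$, including $w_i=0$. We can thus write the state as $\rho=\sigma+w_i\Delta$, where
\begin{equation*}
\Delta=\frac tN\,\frac{\id}4\otimes Q_i
\end{equation*}
and $\sigma\geq\id/(12k^2)$ is a fixed state.

Let $\delta_j$ be the difference between the $j$th moments of $\nu_{\rm e}$ and $\nu_{\rm s}$. Then $\delta_j=0$ for $j\leq6$ and $|\delta_j|\leq2$ for all $j$. In step $i$ the average of $\rho^{\otimes n}$ changes by
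\begin{equation*}
X=\sum_{A\subseteq\{1,\dots,n\}}\delta_{|A|}\;\E[\Delta^{\otimes A}]\otimes\sigma^{\otimes A^c}.
\end{equation*}
The Cauchy-Schwarz inequality gives $\|X\|_1^2\leq\Tr[X(\sigma^{-1})^{\otimes n}X]$. In this trace, terms with two different subsets vanish because $\Tr\Delta=0$. Moreover, $Q_i$ is the orthogonal projection of $P_i$ onto the traceless operators, so $\|\E Q_i^{\otimes j}\|_2^2\leq h_j$ by \eqref{hj}. Using \eqref{series}, we find
\begin{align*}
\|X\|_1^2&\leq4\sum_{j\geq7}\binom nj(12k^2)^j\left(\frac{t^2}{4N^2}\right)^jh_j\\
&\leq4\sum_{j\geq7}\frac{\lambda^jh_j}{j!}=O(k^{-7}).
\end{align*}
Each step changes the average of $f$ by at most $O(k^{-7/2})+e^{-\Omega(k)}$, and there are $N\leq c_1k^3$ steps.\qed\\

To finish the proof of Theorem \ref{main}, choose
\begin{equation*}
N=\left\lfloor\min\left\{c_1k^3,\Big(\frac{c_2t_0k}{\gamma}\Big)^2\right\}\right\rfloor,\qquad t=\frac{\gamma\sqrt N}{c_2k}.
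\end{equation*}
Then $t\leq t_0$, and $N\geq512k^2$ if $d_0$ is large enough and $\gamma_0$ small enough. For a procedure with resolution $\gamma$ and $\epsilon=1/3$, the average of $f$ is at most $1/3$ under $\nu_{\rm s}$. By Observation \ref{far} it is at least $2/3-o(1)$ under $\nu_{\rm e}$. Observation \ref{close} therefore forces $\lambda>k/2$, that is,
\begin{equation}
n>\frac{c_2^2\,kN}{6\gamma^2}\geq c\,\min\left\{\frac{d^3}{\gamma^4},\frac{d^4}{\gamma^2}\right\}.
\end{equation}

\section{Local measurements}

The optimal procedure measures many copies jointly. We now show that, at fixed $\gamma$, a saving of a factor $d$ over tomography is also available when two parties measure locally, one run at a time. Tomography with single-copy measurements requires $\Omega(d^6/\gamma^2)$ runs \cite{CHLLS}.

The source may now have memory: the state $\rho_i$ of run $i$ can depend arbitrarily on earlier outcomes. Each party measures in a fresh Haar-random basis that is unknown to the source, obtaining vectors $a_i$ and $b_i$. We form the usual linear estimator \cite{Shadows}
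\begin{equation*}
S_i=\big[(d+1)\proj{a_i}-\id\big]\otimes\big[(d+1)\proj{b_i}-\id\big].
\end{equation*}
Its mean given the past is $\rho_i$. It satisfies $\|S_i\|_\infty=d^2$ and $\|S_i\|_2^2=s:=(d^2+d-1)^2$. Let $\bar S$ and $\bar\rho$ be the averages of $S_i$ and $\rho_i$ over the $n$ runs, and assign the region
\begin{equation}\label{ball}
R=\left\{\sigma\in\Den:\|\bar S-\sigma\|_2^2\leq\frac sn+\frac{10d^2}{n\sqrt\epsilon}\right\}.
\end{equation}
Entanglement is reported if $R$ contains no separable state.

\begin{obs}\label{local}
For every source, $\bar\rho\in R$ with probability at least $1-\epsilon$. In particular, a source of separable states is reported as entangled with probability at most $\epsilon$. If all $\rho_i$ equal a state $\rho$ with $\dist(\rho)\geq\gamma$, and
\begin{equation}\label{localn}
n\geq C\left(\frac{d^5}{\gamma^4}+\frac{d^4}{\gamma^2\sqrt\epsilon}\right),
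\end{equation}
then entanglement is reported with probability at least $0.99-\epsilon$.
\end{obs}

\textit{Proof:} We first bound the conditional variance of $\Tr(S_iX)$ for Hermitian $X$. If both partial traces of $X$ vanish, the third Haar moments give
\begin{equation*}
\E[\Tr(S_iX)]^2=\frac{(d+1)^2}{(d+2)^2}\sum_{\pi,\pi'}\Tr\big[(\pi\otimes\pi')(\rho_i\otimes X\otimes X)\big],
\end{equation*}
where $\pi$ and $\pi'$ permute the three copies of each party. A term vanishes if either permutation fixes a copy carrying $X$, which leaves nine terms. Each of them is a contraction of $X$, $X$ and a marginal of $\rho_i$ (possibly $\rho_i$ itself or its trace) in which no tensor is contracted with itself. By the Cauchy-Schwarz inequality, its modulus is at most $\|X\|_2^2$.

The same calculation for one party gives the bound $3\|X\|_2^2/d$ when $X$ is a traceless operator of one party tensored with $\id$. Splitting a general $X$ into these orthogonal parts and a multiple of $\id$, we obtain
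\begin{equation}\label{var}
\operatorname{Var}\Tr(S_iX)\leq(9+6/d)\|X\|_2^2\leq12\|X\|_2^2 .
\end{equation}

Let $Z_i=S_i-\rho_i$ and $Y_i=\sum_{j\leq i}Z_j$. Then
\begin{equation*}
n^2\|\bar S-\bar\rho\|_2^2=\sum_i\|Z_i\|_2^2+2\sum_i\Tr(Z_iY_{i-1}).
\end{equation*}
Each $\|Z_i\|_2^2$ differs from $s$ by at most $3d^2$. The last term is a martingale. By \eqref{var} and $\E\|Y_i\|_2^2\leq is$, its variance is at most $24sn^2\leq(7d^2n)^2$. Chebyshev's inequality shows that, with probability at least $1-\epsilon$,
\begin{equation}\label{shell}
\left|\,\|\bar S-\bar\rho\|_2^2-\frac sn\right|\leq\frac{10d^2}{n\sqrt\epsilon}.
\end{equation}
This proves the first claim. The second follows because $\Sep$ is convex.

For the third, put $Z=\bar S-\rho$. Every separable $\sigma$ satisfies $\|\rho-\sigma\|_2\geq2\gamma/d$, and hence
\begin{equation}\label{power}
\|\bar S-\sigma\|_2^2\geq\|Z\|_2^2+\frac{4\gamma^2}{d^2}-2|\Tr(Z\rho)|-2\|Z\|_\times ,
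\end{equation}
where $\|Z\|_\times$ is the maximum of $|\bra{a,b}Z\ket{a',b'}|$ over unit product vectors. By \eqref{var}, $\Tr(Z\rho)$ has variance at most $12/n$. For a fixed unit vector $y$, the quantity $\bra yZ\ket y$ is an average of independent centered variables bounded by $d^2+1$ and with variance at most $12$. Bernstein's inequality and a union bound over the net \eqref{net} of the Appendix then give, with probability at least $0.99$,
\begin{equation*}
|\Tr(Z\rho)|+\|Z\|_\times=O\left(\sqrt{\frac dn}+\frac{d^3}n\right).
\end{equation*}
Under \eqref{localn}, both this quantity and the right side of \eqref{shell} are less than $\gamma^2/d^2$. Equations \eqref{shell} and \eqref{power} then place every separable state outside $R$.\qed

\section{Conclusion}

We have determined the number of runs needed for reliable verification of an unknown bipartite state. For $\gamma\gtrsim d^{-1/2}$ it is of order $d^3/\gamma^4$. For smaller $\gamma$ it is of order $d^4/\gamma^2$, the cost of full tomography. The statements produced have the same interpretation as those of Ref.~\cite{Source}, but they need no witness, and at fixed resolution and large $d$ they are reached well below the minimum number of runs of that procedure.

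These results concern the number of runs only. The optimal measurement is obtained from a minimax argument, and we have given no efficient implementation of it. The constants are large, so we claim no advantage for two qubits. Like Ref.~\cite{Source}, we assume that the measurements are free of systematic errors. It remains open to find the optimal dependence on $\epsilon$, to match \eqref{upper} from below for many parties, and to decide whether \eqref{localn} is optimal among local strategies.

\appendix*
\section*{Appendix}

Here we prove Observation \ref{random}. We begin with a standard net bound. There is a set $\mathcal Y$ of $e^{O(k)}$ unit vectors in $\mathbb C^k\otimes\mathbb C^k$ such that every Hermitian $V$ satisfies
\begin{equation}\label{net}
\|V\|_\times\leq4\max_{y\in\mathcal Y}|\bra yV\ket y|.
\end{equation}
To see this, take a $1/8$-net of the unit sphere of $\mathbb C^k$ with at most $17^{2k}$ points. Moving the four vectors in $\bra{a,b}V\ket{a',b'}$ to the net changes its value by at most $\|V\|_\times/2$. For products $u,u'$ of net vectors, the polarization identity bounds $|\bra uV\ket{u'}|$ by twice the largest value of $|\bra yV\ket y|$ over the normalized nonzero vectors $u+i^lu'$, $l=0,\dots,3$. These vectors form $\mathcal Y$.

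\textit{Part (a).} We use Tikhomirov's theorem \cite{Tik} for sixth moments. Let $X_1,\dots,X_N$ be independent copies of a centered random vector $X\in\mathbb R^q$ with identity covariance, such that $\E\langle X,y\rangle^6\leq B$ for all unit $y$. If $N\geq2q$, then with probability at least $1-1/q$,
\begin{equation*}
\Big\|\frac1N\sum_iX_iX_i^T-\id\Big\|_\infty\leq C\left(\frac{\max_i\|X_i\|^2}{N}+B^{1/3}\sqrt{\frac qN}\right).
\end{equation*}
Take $X_i=\sqrt2\,k\,a_i\otimes b_i$, viewed as a real vector of dimension $q=2k^2$. Its distribution is invariant under a global phase and $\E P_i=\id/k^2$, so it is centered with identity covariance. We have $\|X_i\|^2=q$, and \eqref{hj} allows $B=288$. Finally,
\begin{equation*}
2k^2\bra yP_i\ket y=\langle X_i,y\rangle^2+\langle X_i,\mathrm iy\rangle^2
\end{equation*}
in terms of the real inner product. Hence $k^2\|V\|_\infty/N\leq Ck/\sqrt N$, as claimed.

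\textit{Part (b).} The quantity $g=\|\sum_iP_i\|_\infty^{1/2}$ is the operator norm of the matrix with columns $a_i\otimes b_i$. It is a $\sqrt2$-Lipschitz function on a product of unit spheres of $\mathbb C^k$ with the Euclidean metric. Such a function exceeds its median by more than one with probability $e^{-\Omega(k)}$, regardless of the number of spheres \cite{Ledoux}. By part (a) the median is $O(\sqrt N/k)$. Since $\sqrt N/k\geq2$, the claim follows after increasing $C_1$.

\textit{Part (c).} The operators $V^\Gamma$ and $V$ have the same distribution, so we work with $V$. Fix a unit vector $y$. The variable $x=\bra yP_i\ket y$ is nonnegative, with $\E x=k^{-2}$ and $\E x^j\leq h_j$. For every real $\theta\leq k/2$,
\begin{equation*}
\E e^{\theta x}\leq1+\theta/k^2+4\theta^2/k^4 .
\end{equation*}
For $\theta\geq0$ this follows from \eqref{series}, and for $\theta<0$ from $e^{-v}\leq1-v+v^2/2$ with $v\geq0$. By independence,
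\begin{equation}\label{mgf}
\E e^{\theta\bra yV\ket y}\leq e^{4N\theta^2/k^4}\leq e^{4c_1\theta^2/k}.
\end{equation}

Assume $c_1\leq1$. Taking $\theta=\pm k/2$ shows that $|\bra yV\ket y|>v$ has probability at most $2e^{k-kv/2}$. By \eqref{net}, there is a constant $C_2$, independent of $c_1$, such that $\|V\|_\times\leq C_2$ with probability $1-o(1)$.

Let $y,y'$ be unit vectors of Schmidt rank at most two. The vectors $y\pm y'$ have Schmidt rank at most four, so their Schmidt coefficients sum to at most twice their norms. On the event just described,
\begin{align*}
|\bra yV\ket y-\bra{y'}V\ket{y'}|&\leq|\bra{y-y'}V\ket{y+y'}|\\
&\leq8C_2\|y-y'\|.
\end{align*}
Put $\alpha=10^{-3}$. It is thus enough to prove $\bra yV\ket y\geq-\alpha/2$ on an $\alpha/(16C_2)$-net of these vectors. Discretizing the Schmidt decomposition gives such a net with $e^{C_3k}$ points, where $C_3$ is independent of $c_1$. By \eqref{mgf} with $\theta=-\alpha k/(16c_1)$, each point fails with probability at most $\exp[-\alpha^2k/(64c_1)]$. For sufficiently small $c_1$, a union bound completes the proof.\qed

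\begin{thebibliography}{99}

\bibitem{GT} O. G\"uhne and G. T\'oth, Phys. Rep. \textbf{474}, 1 (2009).

\bibitem{Source} J. M. Arrazola, O. Gittsovich, J. M. Donohue, J. Lavoie, K. J. Resch, and N. L\"utkenhaus, \textit{Reliable entanglement verification}, arXiv:1302.1182.

\bibitem{CR} M. Christandl and R. Renner, Phys. Rev. Lett. \textbf{109}, 120403 (2012).

\bibitem{Regions} P. Faist and R. Renner, Phys. Rev. Lett. \textbf{117}, 010404 (2016); J. Wang, V. B. Scholz, and R. Renner, Phys. Rev. Lett. \textbf{122}, 190401 (2019).

\bibitem{Witness} B. Dirkse, M. Pompili, R. Hanson, M. Walter, and S. Wehner, Quantum Sci. Technol. \textbf{5}, 035007 (2020); M. Navarro and L. Zambrano, arXiv:2606.31913.

\bibitem{MdW} A. Montanaro and R. de Wolf, \textit{A survey of quantum property testing}, arXiv:1310.2035.

\bibitem{BO} C. B\u{a}descu and R. O'Donnell, \textit{Lower bounds for testing complete positivity and quantum separability}, arXiv:1905.01542.

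\bibitem{Tomo} R. O'Donnell and J. Wright, \textit{Efficient quantum tomography}, in Proc. STOC (2016); see also J. Haah, A. W. Harrow, Z. Ji, X. Wu, and N. Yu, IEEE Trans. Inf. Theory \textbf{63}, 5628 (2017).

\bibitem{AS} G. Aubrun and S. Szarek, \textit{Dvoretzky's theorem and the complexity of entanglement detection}, Discrete Analysis 2017:1.

\bibitem{Zhang} Y. Zhang, \textit{Complexity of self-consistent entanglement certification}, arXiv:2610.08757.

\bibitem{BM} M. Bernasconi and G. Malavolta, \textit{Polynomial-time algorithms for nuclear tensor norms and multipartite quantum separability}, arXiv:2610.03637.

\bibitem{ADK} J. Acharya, C. Daskalakis, and G. Kamath, \textit{Optimal testing for properties of distributions}, in Proc. NIPS (2015).

\bibitem{BOW} C. B\u{a}descu, R. O'Donnell, and J. Wright, \textit{Quantum state certification}, in Proc. STOC (2019).

\bibitem{JRSWW} M. Junge, R. Renner, D. Sutter, M. M. Wilde, and A. Winter, Ann. Henri Poincar\'e \textbf{19}, 2955 (2018).

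\bibitem{FR} O. Fawzi and R. Renner, Commun. Math. Phys. \textbf{340}, 575 (2015).

\bibitem{BH} F. G. S. L. Brand\~ao and A. W. Harrow, Commun. Math. Phys. \textbf{353}, 469 (2017).

\bibitem{COPW} S. Chen, R. O'Donnell, A. Pelecanos, and J. Wright, \textit{Online shadow tomography matching the classical bounds}, arXiv:2607.29686.

\bibitem{PGM} F. G. Jeronimo, Q. Huang, and L. Liu, arXiv:2608.06345; S. Grewal, A. Pelecanos, J. Spilecki, E. Tang, and J. Wright, arXiv:2610.06781.

\bibitem{BO2} C. B\u{a}descu and R. O'Donnell, \textit{Improved quantum data analysis}, arXiv:2011.10908.

\bibitem{WY} Y. Wu and P. Yang, IEEE Trans. Inf. Theory \textbf{62}, 3702 (2016).

\bibitem{FOW} M. Fanizza, R. O'Donnell, and C. Wadhwa, \textit{Spectrum estimation is almost as hard as tomography}, arXiv:2607.29680; Q. Wang, arXiv:2608.02600.

\bibitem{CHLLS} S. Chen, B. Huang, J. Li, A. Liu, and M. Sellke, \textit{When does adaptivity help for quantum state learning?}, in Proc. FOCS (2023).

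\bibitem{Shadows} M. Gu\c{t}\u{a}, J. Kahn, R. Kueng, and J. A. Tropp, J. Phys. A \textbf{53}, 204001 (2020); H.-Y. Huang, R. Kueng, and J. Preskill, Nat. Phys. \textbf{16}, 1050 (2020).

\bibitem{Tik} K. Tikhomirov, \textit{Sample covariance matrices of heavy-tailed distributions}, Int. Math. Res. Not. (2018), arXiv:1606.03557, Theorem 1 and Corollary 2.

\bibitem{Ledoux} M. Ledoux, \textit{The Concentration of Measure Phenomenon} (American Mathematical Society, 2001).

\end{thebibliography}

\end{document}
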